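\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb Z}\newcommand\Q{\mathbb Q}\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}\newcommand\A{\mathbb A}\newcommand\T{\mathbb T}
\newcommand\cO{\mathcal O}\newcommand\cF{\mathcal F}\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}\newcommand\cN{\mathcal N}\newcommand\cA{\mathcal A}
\newcommand\cX{\mathcal X}\newcommand\cS{\mathcal S}
\newcommand\p{\mathfrak p}\newcommand\fr{\mathfrak r}\newcommand\m{\mathfrak m}
\newcommand\fa{\mathfrak a}\newcommand\fg{\mathfrak g}
\newcommand\bU{\mathbf U}\newcommand\bV{\mathbf V}
\newcommand\rb{\bar\rho}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
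\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}

\title[Ring class fields of mixed signature]{Elliptic curves of analytic rank zero over ring class fields of mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$, and let $K/F$ be a quadratic extension which is not totally real. We prove that if $L(E/K,\chi,1)\neq0$ for a ring class character $\chi$ of $K$, then the $\chi$-part of the Mordell--Weil group of $E$ vanishes. This was known when $K$ is a CM field. The new cases include the almost totally real and almost totally complex extensions, whose arithmetic has so far been studied through conjectural Darmon points. The proof restricts a Hilbert modular form of weight one to the superspecial locus in characteristic $p$, and uses Hirzebruch--Zagier cycles on Shimura surfaces ramified at $p$.
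\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E$ be a modular elliptic curve over a totally real field $F$, and let $K/F$ be a quadratic extension. A \emph{ring class character} of $K$ is a finite order character $\chi$ of $\A_K^\times/K^\times\A_F^\times$. If $H/K$ is the abelian extension cut out by $\chi$, write $E(H)^\chi$ for the $\chi$-eigenspace of $E(H)\otimes\C$. The function $L(E/K,\chi,s)$ is entire, and the conjecture of Birch and Swinnerton-Dyer takes the following form.

\vspace{0.2cm}
{\bf Conjecture (BSD$_\chi$).} $\dim E(H)^\chi\overset{?}{=}\ord_{s=1}L(E/K,\chi,s)$.
\vspace{0.2cm}

What is known about it depends on the signature of $K$.
\begin{enumerate}
\item[a)] If $K$ is a CM field, there are Heegner points. In analytic rank zero the conjecture was established by Bertolini--Darmon \cite{BD97}, \cite{BD05}, Longo \cite{Lo} and, in general for curves without complex multiplication, Nekov\'a\v r \cite{Ne12}.

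\item[b)] If $F=\Q$ and $K$ is real, the case of analytic rank zero was deduced from the conjectural algebraicity of Darmon points in \cite{BDD} and \cite{LRV}. Darmon and Rotger \cite{DR} then proved it unconditionally, using $p$-adic families of diagonal cycles.

\item[c)] If $K$ has both real and complex places, there are the archimedean points of Darmon \cite[Ch.~8]{Da}, G\"artner \cite{Ga} and Guitart--Rotger--Zhao \cite{GRZ}, whose algebraicity is conjectural. This case includes the almost totally real (ATR) and almost totally complex (ATC) extensions. For characters of order dividing $4$ one can pass to a totally real field. Beyond these, we know of no earlier result on (BSD$_\chi$) for curves without complex multiplication.
\end{enumerate}

The main result of this article settles case c) in analytic rank zero. Write $\Sel_p(E/H)\subset H^1(H,E[p])$ for the $p$-Selmer group.

\begin{theorem}\label{main}
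Let $E/F$ be a modular elliptic curve without complex multiplication, let $K/F$ be a quadratic extension and let $\chi$ be a ring class character of $K$. If $K$ is totally real, assume that $j(E)$ is not integral. If $L(E/K,\chi,1)\ne0$, then
\[
E(H)^\chi=0.
\]
Moreover, the $\chi$-part of $\Sel_p(E/H)$ vanishes for a set of primes $p$ of positive density.
\end{theorem}

When $K$ is not totally real, nothing is assumed about the degree of $F$ or the conductors of $E$ and $\chi$. In particular $E$ need not be parametrized by a Shimura curve. Factoring the $L$-function gives the following consequence.

\begin{corollary}
Let $E/F$ be a modular elliptic curve without complex multiplication. Let $M$ be either a ring class field of a quadratic extension of $F$ which is not totally real, or a cubic extension of $F$ which is not totally real. If $L(E/M,1)\neq0$, then $E(M)$ is finite.
\end{corollary}

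We do not prove that Darmon points are algebraic, and the case of analytic rank one, which is the subject of \cite[Conjecture 1.1]{GRZ}, remains open. We construct directly the ramified cohomology classes that Darmon points on congruent abelian varieties would supply. There are three steps.
\begin{itemize}
\item We add two quadratic characters to $\Ind_K^F\chi$ and obtain the Asai representation of a Hilbert modular form of weight one. The $L$-value is then detected by a period in coherent cohomology. Restriction to the superspecial points modulo $p$ moves this period to a totally definite quaternion algebra ramified at $p$ (\S\ref{sec2}).

\item To use the period we need $E[p]$ to be in general position at the primes above $p$, and in particular non-split. This is not known to happen for infinitely many $p$. We therefore deform $E[p]$ over $\F_p[t]/(t^N)$, in such a way that a given Selmer class survives (\S\ref{sec3}).

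\item The period is the residue of a class coming from a Shimura curve in a Shimura surface, both with bad reduction at $p$. A computation with Breuil--Kisin modules shows that this class satisfies the Selmer condition of $E$ at $p$, up to a bounded power of $t$ (\S\ref{sec4}).
\end{itemize}

Several ideas are borrowed. Completing a ring class character to a representation built from weight one forms comes from \cite{DR}; Asai representations of weight one forms over real quadratic fields were considered by Fornea and Jin \cite{FJ}. Restriction to supersingular points is due to Serre \cite{Se96}. The classes of \S\ref{sec4} and their residues are modelled on the work of Liu \cite{Liu} in weight two over $\Q$, which extends the method of \cite{BD05}. The use of auxiliary primes in \S\ref{sec3} follows Taylor--Wiles \cite{TW} and Ramakrishna \cite{Ra}.

\section{Weight one forms and superspecial points}\label{sec2}

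From now on $E$, $K$ and $\chi$ satisfy the hypotheses of Theorem \ref{main}, including $L(E/K,\chi,1)\ne0$. Let $\pi$ be the automorphic representation of $\mathrm{PGL}_2(\A_F)$ attached to $E$. We shall use the following known result.

\begin{theorem}[{\cite[Theorem B]{Ne12}}]\label{known}
If $E'/F$ is a modular elliptic curve without complex multiplication and $L(E'/F,1)\neq0$, then $\Sel_p(E'/F)=0$ for all but finitely many $p$.
\end{theorem}

If $\chi^2=1$, then $\Ind\chi=\Ind_K^F\chi$ is a sum of two characters of order at most two, and Theorem \ref{main} follows. So we assume $\chi^2\ne1$. Then $\Ind\chi$ is irreducible and orthogonal, and its determinant is the character $\varepsilon_K$ of $K/F$.

\subsection{Quadratic extensions and Asai representations}
For a quadratic extension $F_1/F$, let $\As$ denote tensor induction from $G_{F_1}$ to $G_F$. We use a fact from class field theory: if $F_1$ is totally real, every finite order Hecke character of $F$ extends to one of $F_1$.

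\begin{proposition}\label{aux}
There are quadratic characters $\eta_1,\eta_2$ of $G_F$, a totally real quadratic extension $F_1/F$, and a totally odd irreducible dihedral Artin representation $\varrho$ of $G_{F_1}$, with the following properties.
\begin{enumerate}
\item $L(E,\eta_i,1)\ne0$ for $i=1,2$, and $(\eta_1,\eta_2)$ maps $G_H$ onto $\{\pm1\}^2$.
\item $\tau:=\Ind\chi\oplus\eta_1\oplus\eta_2$ is isomorphic to $\As(\varrho)$, its determinant is $\varepsilon_{F_1}$, and $\det\varrho$ is trivial on $\A_F^\times$.
\item The automorphic representation $\pi_1$ attached to $\varrho$ contains a holomorphic form $g$ of parallel weight one whose restriction $G=g|_F$ has a non-zero $\pi$-component.
\end{enumerate}
\end{proposition}

\begin{proof}
For an orthogonal representation $\beta$ of $G_{F_v}$ put
\[
w_v(\beta)=\epsilon(\tfrac12,\pi_v\otimes\beta)\,\det\beta(-1)\,\epsilon(\tfrac12,\pi_v)^{\dim\beta}\in\{\pm1\}.
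\]
This is multiplicative in direct sums. It equals $1$ if $\pi_v$ is a principal series, and $\det\beta(-1)$ if $v$ is real. If $\pi_v$ is a discrete series, it takes both values on quadratic characters \cite{Wa}.

At each real place $v$, with complex conjugation $c_v$, prescribe $\eta_1$ and $\eta_2$ so that $\tr\tau(c_v)=0$. Then $w_v(\tau)=1$. At each finite place where $\pi_v$ is a discrete series, prescribe them so that $w_v(\tau)=1$. Since $\pi\otimes\Ind\chi$ has root number $+1$, the twists $\pi\otimes\eta_1$ and $\pi\otimes\eta_2$ have the same root number. We can change both root numbers, keeping the conditions above, at a real place which is complex in $K$ or at a pole of $j(E)$. So we may take both to be $+1$. By \cite[Theorem B]{FH}, there are infinitely many $\eta_i$ with the prescribed local components and $L(E,\eta_i,1)\neq0$. This gives (1).

Let $F_1$ be the field cut out by $\det\tau$; it is totally real and quadratic over $F$. The group $\mathrm{GO}_4(\C)$ is the quotient of $\GL_2(\C)\wr S_2$ by the subgroup of scalars $(z,z^{-1})$. Thus the obstruction to lifting $\tau$ lies in $H^2(F,\C^\times(\varepsilon_{F_1}))$. By Tate's theorem $H^2(F_1,\C^\times)=0$, so this group is the cokernel of the restriction of finite order Hecke characters from $F_1$ to $F$, which is zero. A lift gives a representation $\varrho$ satisfying (2). At a real place of $F$, the two conjugations of $F_1$ have equal determinants under $\varrho$, and the product of their traces is zero. Hence $\varrho$ is totally odd.

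The group $\tau(G_{KF_1})$ lies in the torus $\mathrm{SO}_2\times\mathrm{SO}_2$, on which the other elements of $G_{F_1}$ act by inversion. So $\varrho$ is induced from $KF_1$. The ratio of its two characters is the restriction of $\chi^{\pm1}\eta_1$, which is non-trivial by (1). Thus $\varrho$ is irreducible.

Finally $L(\frac12,\pi\otimes\As\varrho)\neq0$. By \cite[Theorem 1.1]{PS}, the period of $\pi\times\pi_1$ is non-zero on some quaternion algebra over $F$. This algebra is split at infinity because $\pi_1$ has weight one. It is split at a finite place $v$ because $w_v(\tau)=1$ (\cite{Pr}, \cite{PS}). At a real place, the product of two lowest weight vectors of weight one generates the holomorphic discrete series of weight two, so holomorphic vectors are test vectors. This gives (3).
\end{proof}

We take $g$ with algebraic Fourier coefficients. Let $\tilde H$ be a finite Galois extension of $\Q$ containing the splitting fields of $\varrho$ and $\tau$ and the values of $\chi$. Let $\Sigma$ be a finite set of primes of $F$ outside which $E$, $\tilde H/F$ and $g$ are unramified. Choose a level $U_1$ for $g$ which is maximal outside $\Sigma$ and has neat image in $\mathrm{PGL}_2$, and put $U=U_1\cap\GL_2(\A_F^\infty)$.

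\subsection{The choice of $p$}
For a prime $p$, fix an embedding $\bar\Q\subset\bar\Q_p$. Put $\rb=E[p]$ and $\fa=\mathrm{ad}^0\rb$.

\begin{lemma}\label{goodp}
The following hold for a set of primes $p\geq5$ of positive density.
\begin{enumerate}
\item[(P1)] $p$ splits completely in $\tilde H$ and is prime to $\Sigma$ and $[\tilde H:\Q]$. For every $\p\mid p$ we have $a_\p(E)\not\equiv0,\pm1\pmod p$.
\item[(P2)] $\rb(G_{\tilde H})=\GL_2(\F_p)$.
\item[(P3)] $H^0(F_v,\rb\otimes\bar\tau)=H^0(F_v,\fa(1))=0$ for $v\in\Sigma$.
\item[(P4)] The form $g$ is $p$-integral. No other Hecke eigensystem of weight two and level $U$ is congruent to $\pi$, and the $\pi$-component of $G$ is non-zero modulo $p$.
\item[(P5)] $\Sel_p(E^{\eta_i}/F)=0$ for $i=1,2$.
\item[(P6)] $\rb$ has no non-trivial deformation over $\F_p[t]/(t^2)$ which has cyclotomic determinant, is flat at $p$, and is unramified outside $\Sigma$ and $p$.
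\end{enumerate}
\end{lemma}

\begin{proof}
The primes with $a_\p\in\{0,\pm1\}$ have density zero \cite{Se81}, which gives (P1). The other conditions hold for all large $p$. For (P2) this is Serre's open image theorem. Condition (P3) follows from the weights of Frobenius at primes of potentially good reduction, and from the Tate curve at the others. Condition (P4) is clear, and (P5) is Theorem \ref{known}. By (P3), the deformations in (P6) are minimally ramified. By the minimal $R=\T$ theorem \cite[Theorem 9.1]{Fu}, their universal ring is a local component of a Hecke algebra of level independent of $p$. For large $p$ this component is $\Z_p$.
\end{proof}

Fix such a prime $p$. Let $W$ be the reduction of $\Ind\chi$, which is defined over $\F_p$, and put $\bar V=\rb\otimes W$. By (P2), $\bar V$ is absolutely irreducible.

All lifts of $\rb$ will have cyclotomic determinant. A lift $\rho$ is \emph{ordinary} at $\p\mid p$ if it has a free unramified quotient $\rho^-=\rho/\rho^+$ of rank one. By (P1), this is equivalent to being flat. Let $\rho$ be ordinary at all $\p\mid p$, let $W'$ be one of $W,\eta_1,\eta_2$, and put $V=\rho\otimes W'$ and $V^\pm=\rho^\pm\otimes W'$. A class in $H^1(F_\p,V)$ is \emph{ordinary} if its image in $H^1(F_\p,V^-)$ is zero. By (P1), it is enough that this image be unramified. Ordinary classes are orthogonal to each other under the local Tate pairing.

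Let $\Sel(V)\subset H^1(F,V)$ be the group of classes which are ordinary above $p$ and unramified elsewhere. By (P3), all the local cohomology of $V$ at $\Sigma$ vanishes. By (P5), $\Sel(\rb\otimes\eta_i)=0$. Since $p\nmid[H:F]$, Theorem \ref{main} follows once we show
\begin{equation}\label{goal}
\Sel(\bar V)=0.
\end{equation}

\subsection{Restriction to the superspecial locus}
Let $E_0/\bar\F_p$ be a supersingular elliptic curve. Put $D=\mathrm{End}^0(E_0)\otimes F$ and $D_1=D\otimes_FF_1$. These quaternion algebras are ramified exactly at the places above $p$ and $\infty$. For $F'=F$ or $F_1$, with corresponding algebra $D'$, the superspecial points of the Hilbert modular varieties of $F'$ form the prime-to-$p$ isogeny class of $E_0\otimes\cO_{F'}$.

Let $f$ be a $p$-integral cusp form over $F'$, of parallel weight $w$ and level prime to $p$. As in \cite{Se96}, evaluating its reduction on this isogeny class gives a function $f^{ss}$ on $D'^\times\backslash D'^\times(\A^\infty)$ such that
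\[
f^{ss}(xu)=\theta(u)^wf^{ss}(x),\qquad \gamma\cdot f^{ss}=|\det\gamma|^{w/2}(\gamma\cdot f)^{ss}
\]
for $u\in\cO_{D',p}^\times$ and $\gamma\in\GL_2(\A_{F'}^{\infty,p})$. Here $\gamma$ acts unitarily on $f$. The character $\theta$ is the product, over the primes above $p$, of the reduction character with values in $\F_{p^2}^\times$ given by $E_0$. The construction commutes with restriction from $F_1$ to $F$, because the modular embedding is $A\mapsto A\otimes_{\cO_F}\cO_{F_1}$. The values lie in a finite field $k$, which we enlarge when necessary.

Let $\nu(x)=|x|\,\mathrm{Nm}(x_p)\bmod p$, a finite order Hecke character of $F$, and extend it to a character $\nu_1$ of $F_1$ with values in $k^\times$. For $f$ of weight two over $F$ and $f_1$ of weight one over $F_1$, put
\[
\tilde f=f^{ss}\cdot\nu(\Nrd)^{-1},\qquad \tilde f_1=f_1^{ss}\cdot\nu_1(\Nrd)^{-1}.
\]
This again commutes with restriction, and $f\mapsto\tilde f$ is $\GL_2(\A_F^{\infty,p})$-equivariant. The group $\cO_{D,p}^\times$ acts on $\tilde f$ through
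\[
\vartheta=\theta^2/\Nrd=\theta^{1-p}.
\]
For a level $U'$ prime to $p$, let $\cF(U')$ be the space of $k$-valued functions on $D^\times\backslash D^\times(\A^\infty)$ which are invariant under $\A_F^{\infty,\times}$ and the prime-to-$p$ part of $U'$, and transform by $\vartheta$ at $p$. Let $\m$ be the maximal ideal attached to $\rb$ in the algebra of good Hecke operators.

\begin{lemma}\label{nonzero}
The $\m$-component of $\tilde G\in\cF(U)$ is non-zero.
\end{lemma}

\begin{proof}
By (P4), it suffices to show that a section $s$ of $\omega^2$ modulo $p$ which vanishes at all superspecial points is zero. Here $\omega=\bigotimes_{\p\mid p}\omega_\p$ is the Hodge bundle, which is ample on the minimal compactification. The partial Hasse invariants are sections of $\omega_\p^{p-1}$. Their zero loci $Z_\p$ form a normal crossings divisor which misses the cusps, and $\omega_\p$ is torsion on $Z_\p$ (see \cite{GO}).

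Put $Z_J=\bigcap_{\p\in J}Z_\p$. Suppose that $Z_J$ has positive dimension and that $s$ vanishes on $Z_{J'}$ for all $J'\supsetneq J$. Dividing $s|_{Z_J}$ by the partial Hasse invariants outside $J$ gives a section of $\omega^{3-p}$, up to a torsion line bundle. This section is zero because $p>3$. Descending induction on $J$ gives $s=0$.
\end{proof}

\section{Deformations in characteristic $p$}\label{sec3}

Suppose, for a contradiction, that there is a non-zero class $\bar c\in\Sel(\bar V)$. Write $A_m=\F_p[t]/(t^m)$.

\subsection{Local deformations}\label{local}
For $\p\mid p$, let $R_\p$ be the universal framed deformation ring of $\rb|_{G_{F_\p}}$ in characteristic $p$. Let $I_\p^{o}$ be the ideal of ordinary lifts. By (P1), $R_\p/I_\p^{o}$ is a power series ring over $\F_p$ in four variables. Let $I_\p^\vartheta$ be the ideal defining the special fibre of the potentially Barsotti--Tate deformation ring of tame type $\vartheta_\p\oplus\vartheta_\p^{-1}$. The ring $R_\p/I_\p^\vartheta$ has dimension at most four \cite{Ki08} and is generically reduced \cite[Theorem 4.6]{CEGS}. Put
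\[
J_\p=\{h\in R_\p:\ hI_\p^o\subset I_\p^\vartheta\}.
\]
Then $J_\p\not\subset I_\p^o$. This is clear if $I_\p^\vartheta\not\subset I_\p^o$. Otherwise $I_\p^o$ is a minimal prime over $I_\p^\vartheta$, and the two ideals agree after localizing at it.

We may therefore fix an ordinary lift $\rho_\p$ over $\F_p[[t]]$ which is non-split on inertia, and under which $J_\p$ generates a non-zero ideal $(t^{e_\p})$. Choose $n$ such that every $\rho_\p/t^{n+1}$ is non-split on inertia, and put
\[
e=\sum_{\p\mid p}e_\p,\qquad N=e+3n+1.
\]

\subsection{Lifting a Selmer class}

\begin{definition}
A \emph{Taylor--Wiles prime} is a prime $\fr\notin\Sigma$ of $F$, prime to the conductor of $\nu_1$, which splits completely in $\tilde H(\mu_{p^N})$ and for which $\rb(\Frob_\fr)$ has distinct eigenvalues $\alpha_\fr^{\pm1}\in\F_p$.
\end{definition}

At such a prime all the local cohomology of $\rb\otimes\bar\tau$ vanishes.

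A cocycle for $\bar c$ defines an extension of $G_F$-modules
\[
0\to\bar V\to\fg\to\fa\to0,\qquad \gamma(v,X)=(\gamma v-(\gamma X)\bar c(\gamma),\gamma X).
\]
Its Tate dual is $0\to\fa(1)\to\fg^*(1)\to\bar V\to0$. Let $v\cdot v'\in\fa(1)$ denote the symmetric product on $\bar V$ which is dual to the action of $\fa$. Its values span $\fa(1)$.

\begin{lemma}\label{chooseQ}
There is a finite set $Q$ of Taylor--Wiles primes with the following property. Let $x$ be a class which is unramified outside $\Sigma$ and $p$, and locally trivial at $Q$. If $x\in H^1(F,\fa(1))$, then $x=0$. If $x\in H^1(F,\fg^*(1))$, then its image in $H^1(F,\bar V)$ is a multiple of $\bar c$.
\end{lemma}

\begin{proof}
There are finitely many classes to exclude, so it is enough to find one prime for each. Put $F'=\tilde H(E[p],\mu_{p^N})$. By (P2), $\Gal(F'/F)$ has central elements which act on $\bar V$ and on $\fa(1)$ by scalars different from $1$. Hence restriction to $G_{F'}$ is injective on the $H^1$ of these modules. In particular a non-zero $x\in H^1(F,\fa(1))$ maps $G_{F'}$ onto $\fa(1)$.

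Now let $x\in H^1(F,\fg^*(1))$ have image $c'\notin\F_p\bar c$. Since $\bar V$ is absolutely irreducible, $(\bar c,c')$ maps $G_{F'}$ onto $\bar V^2$. For $\gamma,\gamma'\in G_{F'}$, the commutator $[\gamma,\gamma']$ acts trivially on $\fg^*(1)$, and
\[
x([\gamma,\gamma'])=(\gamma-1)x(\gamma')-(\gamma'-1)x(\gamma)
=\pm\bigl(\bar c(\gamma)\cdot c'(\gamma')-\bar c(\gamma')\cdot c'(\gamma)\bigr).
\]
So $x$ maps the commutator subgroup of $G_{F'}$ onto $\fa(1)$.

In either case, choose $\gamma_0$ trivial on $\tilde H(\mu_{p^N})$ with $\rb(\gamma_0)=\diag(\alpha,\alpha^{-1})$ and $\alpha\ne\pm1$. The $\gamma_0$-coinvariants of $\fa(1)$ and of $\fg^*(1)$ are the same line. After multiplying $\gamma_0$ by an element of the subgroup just considered, $x(\gamma_0)$ is non-zero in this line. Now apply Chebotarev's theorem.
\end{proof}

\begin{proposition}\label{lift}
There is a lift $\rho\colon G_F\to\GL_2(A_N)$ of $\rb$, unramified outside $\Sigma$, $Q$ and $p$, such that $\rho|_{G_{F_\p}}$ is equivalent to $\rho_\p/t^N$ for all $\p\mid p$, and $\bar c$ lifts to a class $c\in\Sel(\rho\otimes W)$.
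\end{proposition}

\begin{proof}
We use the Selmer complexes of \cite[Ch.~6]{Ne06}, for the Galois group unramified outside $\Sigma$, $Q$ and $p$. We impose no condition at $\Sigma\cup Q$. At $\p\mid p$ we impose the condition given by the submodule $\bar V^+$ for both $\bar V$ and $\fg$, and by the zero submodule for $\fa$. Write $\tilde H^i$ for their cohomology. There is an exact sequence
\[
\tilde H^1(\fa)\overset{\partial}{\longrightarrow}\tilde H^2(\bar V)\longrightarrow\tilde H^2(\fg).
\]
By Poitou--Tate duality, each $\tilde H^2$ is dual to a group of classes in the Tate dual which are trivialized at $\Sigma\cup Q$. In particular $\tilde H^2(\bar V)=\Sel(\bar V)^*$. The two assertions of Lemma \ref{chooseQ} therefore give:
\begin{enumerate}[(i)]
\item $\tilde H^2(\fa)$ injects into $\bigoplus_{v\in\Sigma\cup Q}H^2(F_v,\fa)$;
\item the image of $\partial$ contains the annihilator of $\bar c$.
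\end{enumerate}

Suppose that $\rho$, its identifications with the $\rho_\p$, and $c$ have been constructed modulo $t^m$, with $m<N$. The obstruction to lifting $\rho$ and the identifications lies in $\tilde H^2(\fa)$. It vanishes at $\Sigma$ by (P3). At $\fr\in Q$ the representation is a sum of two characters, and these lift because $\mathrm N\fr\equiv1\pmod{p^N}$. By (i), there is a lift modulo $t^{m+1}$.

Lift $c$ to a cochain $\tilde c$ of the corresponding Selmer complex, and write $d\tilde c=t^mo$. The class of $o$ in $\tilde H^2(\bar V)$ is the obstruction to lifting $c$. We have
\[
d(\tilde c\cup\tilde c)=t^m(o\cup\bar c-\bar c\cup o),
\]
so $o\cup\bar c=\bar c\cup o$ in $H^3_c(\F_p(1))=\F_p$. The pairing on $\bar V$ is alternating, so also $o\cup\bar c=-\bar c\cup o$. Hence $o$ annihilates $\bar c$. Changing the lift of $\rho$ by $\delta\in\tilde H^1(\fa)$ changes $o$ by $\pm\partial\delta$. By (ii), we can make $o=0$.
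\end{proof}

\subsection{A period with values in $A_N$}
Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{\fr\in Q}(\cO_F/\fr)^\times$. Let $U_Q\subset U$ consist of the matrices which are upper triangular modulo every $\fr\in Q$, and whose ratio of diagonal entries is trivial in $\Delta_Q$. Let $M_Q$ be the localization of $\cF(U_Q)$ at $\m$ and at the operators $\bU_\fr-\alpha_\fr$. For a $p$-integral $f\in\pi_1$, fixed by the integral upper unipotent matrices above $Q$, let $[f]$ denote the component of $\widetilde{f|_F}$ in the generalized eigenspace for these same operators.

\begin{lemma}\label{free}
There is a $p$-integral form $g'\in\pi_1$, fixed by $U_Q$ and obtained from $g$ by operators at the primes above $Q$, such that $[g']$ generates a free $\F_p[\Delta_Q]$-submodule of $M_Q$.
\end{lemma}

\begin{proof}
Fix $\fr\in Q$ with uniformizer $\varpi$. The group $\GL_2(F_1\otimes F_\fr)$ is a product of two copies of $\GL_2(F_\fr)$. Let $\mathbf n(b)$ be the upper unipotent matrix with entry $b$ in the first copy. Start with $\mathbf n(\varpi^{-1})g$, sum its translates by $\diag(a,1)$ for $a$ in the prime-to-$p$ part of $(\cO_F/\fr)^\times$, and apply $\bU=\bU_\fr$. The first step has level $\fr^2$, and $\bU$ lowers the level to $\fr$. Doing this for each $\fr$ gives a form $g'$ fixed by $U_Q$. As $\Delta_Q$ is a $p$-group, it suffices to show that $\sum_{\delta\in\Delta_Q}\delta[g']\neq0$.

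Let $\bU_i$ and $\bV_i=\diag(\varpi^{-1},1)$ be the usual operators in the $i$-th copy. Since $\mathrm N\fr\equiv1$, we have modulo $p$
\[
\bU\bV_1=\bU_2,\qquad\bU\bV_2=\bU_1,\qquad\bU\bV_1\bV_2=1.
\]
Since $\fr$ splits in $\tilde H$, we have $(\bU_i+\bV_i)g=\pm2g$, with the same sign for both $i$. Changing the signs of all $\bU_i$ and $\bV_i$, we may assume that it is $+$. Then
\[
\sum_{a\in(\cO_F/\fr)^\times}\mathbf n(a/\varpi)g=(\bV_1\bU_1-1)g=-(1-\bV_1)^2g.
\]
The relations give $\bU[\bV_1g]=2[g]-[\bV_2g]$, and the same with the indices exchanged. The operators $\bU$ and $\bU\pm1$ are invertible on these components, so
\[
[\bV_1g]=\frac{2}{\bU+1}[g],\qquad \bU[\bV_1^2g]=2[\bV_1g]-\bU^{-1}[g].
\]
It follows that
\[
[(1-\bV_1)^2g]=\frac{(\bU-1)^3}{\bU^2(\bU+1)}[g].
\]
Applying this at each $\fr$, we find that $\sum_\delta\delta[g']$ is obtained from $[g]$ by an invertible operator. Finally $[g]\neq0$ by Lemma \ref{nonzero}: the trace of an $\alpha_\fr$-stabilization back to level prime to $\fr$ is a unit times $\alpha_\fr-\alpha_\fr^{-1}$ times the original eigenvector.
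\end{proof}

Put $G'=g'|_F$.

\begin{proposition}\label{period}
There is an $\F_p$-linear map $\lambda\colon\cF(U_Q)\to A_N$, factoring through $M_Q$, such that $\lambda\circ T_v=\tr\rho(\Frob_v)\,\lambda$ for all $v\nmid p$ outside $\Sigma\cup Q$, and
\[
\lambda(\tilde G')\in t^eA_N^\times.
\]
\end{proposition}

\begin{proof}
Let $R_Q$ be the universal deformation ring of $\rb$ in characteristic $p$, for deformations unramified outside $\Sigma$, $Q$ and $p$. Put $I=\sum_\p I_\p^oR_Q$ and $J=\prod_\p J_\p R_Q$. Inertia at $Q$ makes $R_Q$ an $\F_p[\Delta_Q]$-algebra. By (P6) and Nakayama's lemma, $\F_p[\Delta_Q]$ maps onto $R_Q/I$.

The module $M_Q$ is the reduction of a space of weight two forms on $D^\times$ of type $\vartheta$. By local--global compatibility (\cite{Ca86}, \cite{Sa}, \cite{Ki08}), $R_Q$ acts on $M_Q$, compatibly with $\Delta_Q$, and every $I_\p^\vartheta$ acts as zero. Hence $JM_Q\subset M_Q[I]$. The vector $[g']$ comes from a Hilbert modular form of weight two and level prime to $p$, so it too lies in $M_Q[I]$.

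The ring $\F_p[\Delta_Q]$ is self-injective. By Lemma \ref{free}, it equals $R_Q/I$, and there is an $R_Q$-linear map $\lambda_0\colon M_Q[I]\to R_Q/I$ with $\lambda_0([g'])=1$. The lift $\rho$ gives a homomorphism $\iota\colon R_Q/I\to A_N$. By \S\ref{local}, some $h\in J$ has $\iota(h)\in t^eA_N^\times$. Put $\lambda(f)=\iota\lambda_0(hf)$ for $f\in M_Q$.
\end{proof}

\section{Hirzebruch--Zagier classes}\label{sec4}

\subsection{Construction of the classes}

\begin{lemma}\label{chooseq}
There are infinitely many primes $q$ of $F$, of prime norm $\ell$, such that:
\begin{enumerate}
\item $q$ is inert in $K$ and $\eta_1(q)=\eta_2(q)=-1$;
\item $\ell\not\equiv\pm1\pmod p$ and $\rho(\Frob_q)$ is conjugate to $\diag(1,\ell)$;
\item the restriction of $\bar c$ to $F_q$ is non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{aux}(1) and (P2), there is $\gamma\in G_F$ which acts as in (1) and has $\rb(\gamma)=\diag(1,b)$ with $b\ne\pm1$. Replacing $\gamma$ by a suitable $p$-power, we may assume that $\rho(\gamma)$ has order prime to $p$. It is then conjugate to $\diag(1,b)$. In the same way $-1\in\rho(G_{\tilde H})$. Hence $\bar c$ maps the kernel of $\rho|_{G_{\tilde H}}$ onto $\bar V$. Multiply $\gamma$ by an element of this kernel so that $\bar c(\gamma)\notin(\gamma-1)\bar V$, and apply Chebotarev's theorem.
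\end{proof}

Fix such a prime, with $\ell$ odd, unramified in $\tilde H$, and prime to all the levels and conductors used so far. Then $q$ is inert in $F_1$; call $\mathfrak q$ the prime above it. The eigenvalues of $\tau(\Frob_q)$ are $1,-1,-1,-1$, and the eigenvalue $1$ occurs in $W$. The trace of $\varrho(\Frob_{\mathfrak q})$ equals that of $\tau(\Frob_q)$, and the character $|\cdot|^{1/2}\nu_1^{-1}$ is trivial on $F_q^\times$. Therefore
\begin{equation}\label{Tq}
T_{\mathfrak q}\,\tilde g'=-2\ell\,\tilde g'.
\end{equation}

Let $B$ be the quaternion algebra over $F$ which is ramified at $q$, at the primes above $p$, and at all real places but one. Put $B_1=B\otimes F_1$. At the finite places other than $q$ we identify $B$ with $D$. Let $U'\subset B^\times(\A^\infty)$ be maximal compact at $q$ and $p$, and equal to $U_Q$ elsewhere. Choose an open compact subgroup $U_1'\supset U'$ of $B_1^\times(\A^\infty)$, maximal outside $\Sigma\cup Q$, which acts on $\tilde g'$ through a character $\vartheta_1$.

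Let $X$ and $S$ be the Shimura varieties of $B^\times$ and $B_1^\times$, of levels $U'\A_F^{\infty,\times}$ and $U_1'\A_F^{\infty,\times}$. They are a smooth projective curve and a smooth projective surface over $F$, with a natural map $j\colon X\to S$. Let $\cO$ be the ring of Witt vectors of $k$. The Teichm\"uller lift of $\vartheta_1$ defines an $\cO$-local system $\cL$ of rank one on $S$. Its restriction to $X$, also written $\cL$, is the one attached to $\vartheta$. Let $Y$ and $Y_1$ be the finite Shimura sets of $D^\times$ and $D_1^\times$, with the same levels away from $q$ and maximal level at $q$.

\begin{proposition}\label{reduction}
The map $j$ extends to a morphism $\cX\to\cS$ of projective $\cO_{F,q}$-schemes, with $\cX$ regular and semistable and $\cS$ smooth. The following hold over $\bar\F_\ell$, compatibly with changes of level and Hecke operators away from $q$.
\begin{enumerate}
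\item The special fibre of $\cX$ consists of two families of projective lines, each indexed by $Y$.
\item The supersingular locus of $\cS$ is the support of an ample divisor. It consists of two families of projective lines, each indexed by $Y_1$.
\item In both cases Frobenius exchanges the two families and preserves the indices. The intersection matrices are respectively
\[
\begin{pmatrix}-\ell-1&T_q\\T_q&-\ell-1\end{pmatrix},\qquad
\begin{pmatrix}-2\ell&T_{\mathfrak q}\\T_{\mathfrak q}&-2\ell\end{pmatrix}.
\]
\item The map $j$ sends each line of $\cX$ isomorphically onto a supersingular line. On the indices of each family it is the natural map $Y\to Y_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The assertions about $\cX$ are the \v Cerednik--Drinfeld theorem \cite{BZ}. Those about $\cS$ are in \cite{TX1} and \cite{TX2}. The central twists which occur there are trivial here, because we have divided by $F_q^\times$ and $q$ is inert in $F_1$.

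For $F=\Q$, the compatibility (4) is treated in \cite{Liu}. In general, both integral models are obtained from the PEL varieties attached to $B\otimes F^c$ and $B_1\otimes F^c$, where $F^c/F$ is a CM extension split above $\ell$. On these varieties $j$ is a Serre tensor construction, so it commutes with the uniformization of the basic locus \cite[Theorem 6.30]{RZ}. It is thus induced by $D^\times\subset D_1^\times$ and by a $\GL_2(\Q_\ell)$-equivariant map of Rapoport--Zink spaces. This map restricts the action of $\cO_{B,q}$ on a special formal module to $\Z_{\ell^2}$, and it is a closed immersion. Each family of lines is indexed by the vertices of the tree of $\GL_2(\Q_\ell)$ in the source, and of $\GL_2(\Q_{\ell^2})$ in the target. Since $\GL_2(\Z_\ell)$ fixes a unique vertex of each tree, (4) follows.
\end{proof}

Write $H^i(X)$ and $H^i(S)$ for geometric \'etale cohomology with coefficients in $\cL$. The sheaf $\cL/p$ is non-trivial on every geometric component. Hence $H^0(X)=H^2(X)=0$, and $H^1(X)$ and $H^1(S)$ are torsion-free. By the Matsushima--Shimura theorem, $H^1(S)=0$. The relative cohomology of $j$ is therefore an extension
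\begin{equation}\label{relative}
0\to H^1(X)\to H^2(S,X)\to H^2(S)\to0.
\end{equation}
Let $\m_1$ be the maximal ideal attached to $\tilde g'$ in the algebra of good Hecke operators of $F_1$. Put
\[
T_1=H^1(X)_\m,\qquad T_2=H^2(S)_{\m_1}/\text{torsion}.
\]
We recall their structure. By \cite{Ca86} and \cite{Ca94}, $T_1(1)\simeq\rho^{\mathrm{univ}}\otimes_RM_1$ for some $R$-module $M_1$. Here $R$ is the universal deformation ring of $\rb$ for deformations unramified outside $\Sigma$, $Q$, $q$ and $p$. By \cite{Ne18}, $T_2\otimes\bar\Q_p$ is semisimple. It is a direct sum of the Asai representations of the weight two eigenforms which contribute to it. Their reductions are $\bar\tau(-1)$, as one reads off from the Hecke eigenvalues of $\tilde g'$.

\begin{lemma}\label{T}
The sequence \eqref{relative} induces an extension of $G_F$-lattices
\[
0\to T_1\to T\to T_2\to0,
\]
which is unramified outside $\Sigma$, $Q$, $q$ and $p$.
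\end{lemma}

\begin{proof}
Push out \eqref{relative} to $T_1$ and pull it back to $H^2(S)_{\m_1}$. We may divide the result by its torsion, provided that the connecting map from the torsion of $H^2(S)_{\m_1}$ to $T_1\otimes\Q_p/\Z_p$ is zero. The complement of the supersingular locus is affine, so $H^1(S,\cL/p)$ injects into the cohomology of the dual graph of that locus. Thus $\Frob_q^2$ acts trivially on $H^2(S)[p]$. It acts non-trivially on $\rb(-1)$, which is the only constituent of $T_1/p$. So the connecting map vanishes.

At a prime outside the stated set, the constituents of $T_1[1/p]$ and $T_2[1/p]$ are unramified, and pure of weights $1$ and $2$. (The ramification of $\nu_1$ disappears in the Asai representation, because $\nu$ is unramified away from $p$.) Monodromy lowers weights by two, so it is zero.
\end{proof}

\subsection{Ramification at $q$}
Lift $\tilde g'$ to an $\cO$-valued function in the $\m_1$-part, and place it on both families of supersingular lines. Its cycle class is an element $\xi\in T_2(1)$ which is fixed by $\Frob_q$, and $\m_1\xi\subset pT_2(1)$. Let $I_q$ be the inertia group at $q$, and let $\partial\xi\in H^1(I_q,T_1(1))$ be the boundary of $\xi$ in the extension $T(1)$. A superscript $+$ denotes the summand on which $\Frob_q-1$ is topologically nilpotent. By Lemma \ref{chooseq}(2), $H^1(I_q,\rho)^+$ is free of rank one over $A_N$.

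\begin{proposition}\label{residue}
There is a $G_F$-equivariant map $\psi\colon T_1(1)\to\rho$ such that $\psi(\partial\xi)$ is $t^e$ times a generator of $H^1(I_q,\rho)^+$.
\end{proposition}

\begin{proof}
Work over the strict henselization at $q$. Let $\cF_\cO$ be the module of $\cO$-valued functions of type $\vartheta$ on $Y$, so that $\cF_\cO/p=\cF(U_Q)$. By purity and proper base change, the localization sequence of $\cX$ with coefficients $\cL(1)$ reads
\[
\cF_\cO^2\to\cF_\cO^2=H^2(\cX,\cL(1))\to H^1(I_q,H^1(X)(1))\to H^3_{\cX_s}(\cX,\cL(1)),
\]
where $\cX_s$ is the special fibre. The first map is the intersection matrix. The last term is the homology of the dual graph, twisted by $-1$. Frobenius has eigenvalues $\pm\ell^{-1}$ on it, so its $+$ part is zero. Hence
\begin{equation}\label{components}
H^1(I_q,T_1(1))^+\simeq\cF_{\cO,\m}/(T_q-\ell-1).
\end{equation}

The class $\xi$ comes from $H^2(\cS,\cL(1))$. Up to sign, $\partial\xi$ is the image of $j^*\xi\in H^2(\cX,\cL(1))$, which is the collection of degrees of $\xi$ on the lines of $\cX$. By Proposition \ref{reduction} and \eqref{Tq}, on each family these degrees are given modulo $p$ by
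\[
\bigl((T_{\mathfrak q}-2\ell)\tilde g'\bigr)\big|_Y=-4\ell\,\tilde G'.
\]

Since $\tr\rho(\Frob_q)=\ell+1$, the map $\lambda$ of Proposition \ref{period} factors through \eqref{components}. It is $R$-linear, because $R$ is generated by traces of Frobenius elements. Fix a lift of $\Frob_q$, and identify $M_1$ with the summand of $T_1(1)$ on which its eigenvalue is congruent to $\ell$. This summand maps onto \eqref{components}, so $\lambda$ gives an $R$-linear map $M_1\to A_N$. Tensoring with $\rho^{\mathrm{univ}}$ defines $\psi$, and $\psi$ induces $\lambda$ on $H^1(I_q,\cdot)^+$. Thus $\psi(\partial\xi)=\pm4\ell\,\lambda(\tilde G')$.
\end{proof}

\subsection{The local condition at $p$}
Fix $\p\mid p$, so that $F_\p=\Q_p$. Let $L_0$ be the completed maximal unramified extension of $\Q_p$. Put $L=L_0(\varpi)$ with $\varpi^{p+1}=-p$, and let $\zeta$ be the character by which $\Delta=\Gal(L/L_0)$ acts on $\varpi$. We give $\Q_p(-1)$ Hodge--Tate weight $1$. Regarded as $\Z_p$-lattices, $T_1\subset T$ have the following properties.
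\begin{enumerate}
\item[(H1)] $T[1/p]$ is crystalline over $L$, with weights in $[0,2]$ and positive slopes. The group $\Delta$ acts on its Dieudonn\'e module through $1$, $\zeta$ and $\zeta^{-1}$.
\item[(H2)] $T_1[1/p]$ has weights in $[0,1]$, and only $\zeta$ and $\zeta^{-1}$ occur in it.
\end{enumerate}
Indeed, $T[1/p]$ is potentially semistable \cite{Be}. The eigenforms in $T_1$ and $T_2$ are tame supercuspidal above $p$, so their Galois representations are potentially crystalline of slope $1/2$ there \cite{Sa}. For $T_1$ the type is $\theta^{1-p}\oplus\theta^{p-1}=\zeta\oplus\zeta^{-1}$. For $T_2$ it is $(\theta\oplus\theta^p)^{\otimes2}\otimes\theta^{-1-p}$. The monodromy of $T$ vanishes for reasons of weight, as in Lemma \ref{T}.

\begin{proposition}\label{atp}
Let $T_1\subset T$ be any $G_{L_0}$-lattices satisfying \textup{(H1)} and \textup{(H2)}. Let
\[
0\to V\to\cE\to\F_p(-1)\to0
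\]
be a subquotient of $T/p$ in which $V$ is the image of $T_1$, and suppose $V\simeq\rho_\p(-1)/t^m$. Then the class of $\cE/V^+$ in $H^1(L_0,V^-(1))=\Hom(G_{L_0},A_m)$ is killed by $t^n$.
\end{proposition}

\begin{proof}
We may assume $m>n$. Choose compatible $p$-power roots of $\varpi$, giving an element $u$ of the tilt $\C_p^\flat$. Let $z=u^{1/(p-1)}$, and normalize the valuation by $v(z)=1$. Let $G_\infty\subset G_{L_0}$ be the subgroup fixing $u^{p+1}$. It acts on $z$ through a character of order $p^2-1$, and on $z^{p+1}$ through the cyclotomic character.

Let $M\subset T/p\otimes\C_p^\flat$ be the reduction of the Breuil--Kisin module of $T|_{G_L}$ (see \cite{Ki06}). It is free over $\bar\F_p[[u]]$ and stable under $\varphi$ and $\Delta$. The cokernel of the linearization of $\varphi$ is killed by $u^{2(p+1)}$. By (H1), $\varphi$ is nilpotent on $M/uM$, and $\Delta$ acts there through $1,\zeta^{\pm1}$. Since $T|_{G_L}$ is crystalline, \cite[Proposition 7.1.10]{Gao} gives
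\begin{equation}\label{crys}
(\sigma-1)M\subset u^{1+\frac{p+1}{p-1}}M\otimes\cO_{\C_p^\flat}=z^{2p}M\otimes\cO_{\C_p^\flat}\qquad(\sigma\in G_L).
\end{equation}
Taking intersections and images, $M$ induces a lattice with the same properties on each subquotient of $T/p$.

\emph{The graded pieces.} On a subquotient $\F_p(i)$ with generator $x_0$, the lattice is generated by $z^sx_0$, where
\[
0<s\leq2(p+1),\qquad s+i(p+1)\equiv0\text{ or }\pm(p-1)\pmod{p^2-1}.
\]
Thus $s=p-1$ if $i=0$, and $s\in\{2,p+1,2p\}$ if $i=-1$. For the lattice induced from $T_1$, condition (H2) leaves only $s=2$ when $i=-1$. That lattice is contained in the one induced from $T$. Applying this to all lines, and comparing determinants along a flag, we find that the lattices on $V^+$, $V^-$ and $\F_p(-1)$ are generated by
\[
z^{s_0}V^+,\quad z^{s_1}V^-,\quad z^{s_2}\F_p(-1),\qquad\text{with } s_0=p-1,\ s_1=2,\ s_2\leq2p.
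\]

Lift bases of these to $\Delta$-eigenvectors in the lattice of $\cE$, and divide them by $z^{s_0},z^{s_1},z^{s_2}$. In the resulting basis, $\varphi$ has a unipotent upper triangular block matrix $P=(P_{ij})$, with $v(P_{ij})\geq s_i-ps_j$. By $G_\infty$-equivariance, the exponents of $z$ are congruent to $0$ modulo $p^2-1$ in $P_{12}$, and to $-(p+1)$ in $P_{01}$ and $P_{02}$. Up to integral terms we therefore have
\begin{align*}
P_{01}&=y\,z^{-(p+1)},\\
P_{12}&=b_2\,z^{-2(p^2-1)}+b\,z^{-(p^2-1)},\\
P_{02}&=b'z^{-p(p+1)}+b''z^{-(p+1)},
\end{align*}
with constant matrices $y,b_2,b,b',b''$.

\emph{The Galois action.} Choose $\sigma$ in the wild inertia group which moves $\varpi^{1/p}$. Then $\sigma z=z(1+x)$ with $v(x)=p(p+1)$. The matrix $\Gamma$ of $\sigma$ in our basis is unipotent. By \eqref{crys},
\[
v(\Gamma_{ij})\geq2p+s_i-s_j>0\qquad(i<j).
\]
Since $\sigma$ commutes with $\varphi$, we have $P\varphi(\Gamma)=\Gamma\sigma(P)$. That is,
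\begin{align}
\varphi(\Gamma_{ij})-\Gamma_{ij}&=(\sigma-1)P_{ij}\qquad(j=i+1),\label{e1}\\
\varphi(\Gamma_{02})-\Gamma_{02}+P_{01}\varphi(\Gamma_{12})-(\sigma-1)P_{02}&=\Gamma_{01}\sigma(P_{12}).\label{e2}
\end{align}
If $b_2\ne0$, then $(\sigma-1)P_{12}$ has valuation $p(p+1)-2(p^2-1)<0$, contradicting \eqref{e1}. So $b_2=0$. Now \eqref{e1} gives $v(\Gamma_{12})\geq p+1$, and
\[
\Gamma_{01}=y\,x\,z^{-(p+1)}+(\text{terms of valuation}>p^2-1).
\]
Every term on the left of \eqref{e2} has positive valuation; for the term in $b'$, note that $z^{-p(p+1)}$ is a $p$-th power. Up to terms of positive valuation, the right side is $yb$ times the unit $xz^{-p(p+1)}$. Hence $yb=0$.

\emph{Conclusion.} The matrices $y$ and $b$ are the Artin--Schreier invariants of the extensions $V$ and $\cE/V^+$ restricted to $G_\infty$. In particular $y$ commutes with $t$, so we may view $y$ and $b$ as elements of $\bar\F_p[t]/(t^m)$. The extension $V/t^{n+1}$ is non-split and is given by Kummer classes of units, so it stays non-split on $G_\infty$. Thus $t^{n+1}\nmid y$, and so $t^nb=0$. Therefore $t^n$ times the class of $\cE/V^+$ is a homomorphism which vanishes on $G_\infty$. It is zero, because the fixed field of $G_\infty$ contains no non-trivial Galois extension of $L_0$.
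\end{proof}

\subsection{Proof of the main theorem}
The representation $\bar\tau$ is reducible, so $\xi$ need not generate a copy of $W$ modulo $p$. The next lemma bounds the discrepancy. Let $\cN\subset T_2(1)/p$ be the $k[G_F]$-module generated by the image $\bar\xi$ of $\xi$. It is non-zero by Proposition \ref{residue}.

\begin{lemma}\label{layers}
There are submodules $\cN''\subset\cN'\subset\cN$ such that $\cN/\cN'\simeq W\otimes k$, and both $\cN''$ and $\cN'/\cN''$ are direct sums of copies of $\eta_1$ and $\eta_2$.
\end{lemma}

\begin{proof}
Let $\T$ be the Hecke algebra acting faithfully on $T_2$. Since $\bar\varrho$ is absolutely irreducible, the Asai representations in $T_2(1)$ are specializations of one representation $G_F\to\GL_4(\T)$ lifting $\bar\tau$ (see \cite{Ca94}). By semisimplicity, $\T[G_F]$ acts on $T_2(1)$ through its image $\cA\subset\mathrm M_4(\T)$. The quotient of $\cA$ by its radical $\mathfrak j$ is $\mathrm M_2(k)\times k\times k$. As $\m_1\bar\xi=0$, we have $\cN=\cA\bar\xi$ and $\m_1\cN=0$.

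Let $\epsilon_0\in\cA$ be the projector for the eigenvalue of $\Frob_q$ congruent to $1$. Let $\epsilon_1,\epsilon_2\in\cA$ be orthogonal idempotents lifting the projectors onto $\eta_1,\eta_2$. All three have rank one in $\mathrm M_4(\T)$, so $\epsilon_i\cA\epsilon_i=\T\epsilon_i$. Hence $\epsilon_0\cN=k\bar\xi$. So $W\otimes k$ occurs exactly once in $\cN$, and it is a quotient because $\bar\xi$ generates $\cN$. Let $\cN'$ be the kernel. Then $\epsilon_1+\epsilon_2$ is the identity on $\cN'$, and $\epsilon_i\mathfrak j\epsilon_i=\m_1\epsilon_i$ acts as zero. It follows that $\mathfrak j^2\cN'=0$. Take $\cN''=\mathfrak j\cN'$.
\end{proof}

\begin{proposition}\label{kappa}
Put $V=(\rho/t^{e+1})\otimes W$. There is a class $\kappa\in H^1(F,V)$ which is ordinary above $p$, unramified at all other primes except $q$, and ramified at $q$.
\end{proposition}

\begin{proof}
We may replace $T_1$ and $T$ by their direct sums with $N$ further copies of $T_1$. Extend $\psi$ to these copies by $t^i\psi'$ for $0\le i<N$, where $\psi'$ is defined as follows. Write $\psi(T_1(1))\subset t^{e'}\rho$ with $e'$ maximal. Then $e'\leq e$ by Proposition \ref{residue}, and we take $\psi'=\psi$, viewed as a map to $t^{e'}\rho\simeq\rho/t^{N-e'}$. Its image modulo $t$ is non-zero, hence is all of $\rb$. So after this replacement $\psi$ maps onto $t^{e'}\rho$. Conditions (H1) and (H2), Lemma \ref{T} and the value of $\psi(\partial\xi)$ are unchanged.

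Take the preimage of $\cN$ in $T(1)/p$ and push it out along $\psi$. This gives a subquotient
\[
0\to t^{e'}\rho\to\cE\to\cN\to0
\]
of $T(1)/p$. Proposition \ref{atp} applies, after twisting by $-1$, to every inertia-fixed line in $\cN$. It applies in the same way to the quotients of $\cE$ formed below.

Each copy of $\eta_i$ in $\cN''$ gives a class in $H^1(F,t^{e'}\rho\otimes\eta_i)$. By Proposition \ref{atp}, its reduction modulo $t^{N-n}$ is ordinary above $p$. It is unramified elsewhere by Lemma \ref{T}, because the local cohomology of $\rb\otimes\eta_i$ vanishes at $\Sigma$, at $Q$ and at $q$. (At $q$ the Frobenius eigenvalues are $-1$ and $-\ell$.) By (P5) and induction on the length, this reduction is zero. So modulo $t^{N-n}$ the extension splits over $\cN''$, and we divide by a splitting. Repeating the argument with $\cN'/\cN''$, we obtain a quotient
\[
0\to t^{e'}\rho/t^{N-2n}\rho\to\cE'\to W\otimes k\to0.
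\]

The image of $\bar\xi$ is fixed by $\Frob_q$, so over $\F_p$ it generates a copy of $W$. Restrict $\cE'$ to this copy, and map the coefficients to $\rho/t^{N-3n}=\rho/t^{e+1}$. Since $W$ is self-dual, this defines a class $\kappa\in H^1(F,V)$. It is ordinary above $p$ by Proposition \ref{atp}, and unramified away from $p$ and $q$ as before. None of these operations changes the action of $I_q$ on a lift of $\bar\xi$, except to reduce it modulo $t^{e+1}$. By Proposition \ref{residue}, $\kappa$ is ramified at $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c\in\Sel(V)$ be the reduction modulo $t^{e+1}$ of the class of Proposition \ref{lift}. The sum over all places of the local Tate pairings of $c$ and $\kappa$ is zero. Away from $q$ the two classes are both ordinary or both unramified, so these terms vanish. Hence $\langle c,\kappa\rangle_q=0$.

The eigenvalues of $\Frob_q$ on $V$ are $\pm1$ and $\pm\ell$, and they are distinct. So $H^1_{\mathrm{ur}}(F_q,V)$ and $H^1(F_q,V)/H^1_{\mathrm{ur}}(F_q,V)$ are free of rank one over $A_{e+1}$, and the pairing between them is perfect. By Lemma \ref{chooseq}(3), $c$ generates the first. By Proposition \ref{kappa}, $\kappa$ is non-zero in the second. Thus $\langle c,\kappa\rangle_q\neq0$. This contradiction proves \eqref{goal}, and with it the theorem.
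\end{proof}

\end{document}
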